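\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Localized control of harmonic map heat flow]{Small-Time Global Control of Harmonic Map Heat Flow into Nonpositively Curved Manifolds by a Localized Force}
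\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow from a compact manifold of any dimension into a complete manifold of nonpositive curvature. The only control is a force supported in an arbitrary open subset of the domain. We prove that homotopy is the only obstruction to controllability: every smooth map can be steered exactly, in any positive time, to every trajectory in its homotopy class, and in particular to every harmonic map in that class. No smallness or symmetry is assumed, and a fixed external field is allowed. The proof enlarges, one simplex at a time, a region on which the map is nearly constant. Each enlargement takes place along a single geodesic, where the flow is the linear heat equation. The controls are very large, but convexity of the distance bounds the error independently of their size.
\end{abstract}
\maketitle

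\section{Introduction}

This paper concerns the controlled harmonic map heat flow
\begin{equation}\label{flow}
\left\{
\begin{array}{rll}
\p_t u&=\tau(u)+Z(x,u)+\chi_\omega f,&\text{in}~M\times(0,T),\\
\p_\nu u&=0,&\text{on}~\p M\times(0,T).
\end{array}
\right.
\end{equation}
Here $M$ is a compact connected Riemannian manifold of dimension $n\geq1$, with smooth and possibly empty boundary and outer unit normal $\nu$. The state $u$ takes values in a complete connected Riemannian manifold $N$, and $\tau(u)$ is its tension field. The control $f(x,t)\in T_{u(x,t)}N$ acts on a nonempty open set $\omega\subset M$ with characteristic function $\chi_\omega$. The smooth external field $Z(x,y)\in T_yN$ is given and is not a control. We assume
\begin{equation}\label{field}
\sup|Z|<\infty,\qquad L\triangleq\sup|\nabla_yZ|<\infty,
\end{equation}
which is automatic if $N$ is compact. The main case is $Z=0$.

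When $f=0$ and $Z=-\nabla_yV$, the system is the gradient flow of
\[
\int_M\Big(\frac12|du|^2+V(x,u)\Big)\,dx .
\]
For $N=\Sp^2$ this energy describes a liquid crystal in a magnetic field; see \cite{Chen} for general potentials. For $Z=0$ the flow was introduced by Eells and Sampson \cite{ES}. They showed that if $M$ and $N$ are closed and $N$ has nonpositive curvature, it deforms any map to a harmonic one as $t\to\infty$. Hamilton \cite{Ham} treated manifolds with boundary. A classical solution cannot leave its homotopy class, whatever the control. The basic question is whether anything else limits what a localized force can do, and how long it needs.

For scalar equations the answer is often negative. In $\p_ty-\Delta y+y^3=\chi_\omega f$, absorption bounds the solution away from $\omega$ independently of $f$, so that even approximate controllability fails; see \cite{FCZ} and the references there. Negative curvature also produces absorption. For the hyperbolic plane with metric $dr^2+\cosh^2r\,d\theta^2$, the radial equation is
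\[
\p_tr-\Delta r+|\nabla\theta|^2\sinh r\cosh r=0 .
\]
On the other hand, if $\gamma$ is a geodesic and $\theta$ is a scalar function, then
\begin{equation}\label{geodesic}
\p_t(\gamma\circ\theta)-\tau(\gamma\circ\theta)=(\p_t\theta-\Delta\theta)\,\gamma'(\theta).
\end{equation}
So nothing is absorbed along a geodesic. The difficulty is that a general map does not take its values in one geodesic.

The controllability of the flow was first studied by Liu \cite{Liu}, for maps from a convex domain of $\R^3$ into $\Sp^2$. He steered data contained in a hemisphere to any constant in any time, using a localized field together with a strong uniform field acting on the whole domain. Coron and Xiang \cite{CX} initiated the global theory with a purely localized control, when $M$ is a circle. They proved global controllability to harmonic maps in large time for sphere targets. They also proved small-time controllability between homotopic closed geodesics for every compact target, and the use of \eqref{geodesic} in control is due to them. For wave maps from the circle, Coron, Krieger and Xiang \cite{CKX} showed that global controllability is equivalent to homotopy. In dimension two, Xiang \cite{Xiang} created and prevented blow-up of corotational maps by boundary control, and Jiao and Tai \cite{JT} proved local controllability of the Landau--Lifshitz--Gilbert equation. Forcing by Fourier modes is considered in \cite{MFH}, and optimal control with nonpositively curved targets in \cite{Sri}. In these works a purely localized control is handled near a given solution, in one space dimension, or under a symmetry.

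We answer the question completely for the targets of Eells and Sampson, in all dimensions and for all smooth data. Let $\cS$ be the set of $u\in C^\infty(M,N)$ with $\p_\nu u=0$. Fix $\alpha\in(0,1)$. A classical solution is one of class $C^{2+\alpha,1+\alpha/2}$ that is smooth after the initial time.

\begin{theorem}\label{mainthm}
Assume that $N$ has nonpositive sectional curvature and that \eqref{field} holds. Let $\omega\subset M$ be any nonempty open set and let $T>0$. Let $u_0\in\cS$, and let $v$ be a classical solution of \eqref{flow} on $[0,T]$ with $f=0$. The following are equivalent.
\begin{enumerate}
\item[(i)] The maps $u_0$ and $v(\cdot,0)$ are homotopic.
\item[(ii)] There is a classical solution $u$ of \eqref{flow}, with a smooth control $f$ compactly supported in $\omega\times(0,T)$, such that
\[
u(\cdot,0)=u_0,\qquad u(\cdot,T)=v(\cdot,T).
\]
\end{enumerate}
\end{theorem}

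\begin{cor}\label{maincor}
Under the same assumptions on $N$, $Z$, $\omega$ and $T$, let $u_0,u_1\in\cS$ be homotopic.
\begin{enumerate}
\item[(a)] If $\tau(u_1)+Z(x,u_1)=0$, then $u_0$ can be steered exactly to $u_1$ in time $T$.
\item[(b)] In general, $u_0$ can be steered in time $T$ into any $C^2$ neighborhood of $u_1$. If $\p M=\emptyset$, the same holds for any $C^\infty$ neighborhood.
\end{enumerate}
\end{cor}

Thus a harmonic representative of a homotopy class, which the free flow approaches only in infinite time, is reached in arbitrarily short time by acting on an arbitrarily small ball.

\begin{remark}
The proof starts by replacing the map with one that is constant on each simplex of a fine triangulation, at the price of a small error in $L^1$. Suppose that this map equals $p$ on a connected region meeting $\omega$, and equals $q$ on an adjacent simplex. On their union it takes values in the geodesic through $p$ and $q$. By \eqref{geodesic} and Runge approximation, we can change $p$ into $q$ on the whole region, in as short a time as we wish and almost without affecting the rest of $M$. The region grows in this way until it fills $M$, and the reverse procedure builds the desired map. The true solution is never piecewise constant, but its $L^1$ distance to these model maps is not amplified by the controls. Smoothing and a local result then give exact controllability.
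\end{remark}

\begin{remark}
We do not treat positively curved targets, so Theorem \ref{mainthm} does not contain the result of \cite{Liu}. We note that the uniform field used there cannot be removed while the state is kept in a hemisphere. Let $N=\Sp^2$, $Z=0$ and $u_0\equiv\mathbf e$, and suppose that $\mu=u\cdot\mathbf e$ stays nonnegative. On an interior ball $B$ disjoint from $\omega$ we have $\p_t\mu-\Delta\mu=|\nabla u|^2\mu\geq0$. Comparison with the Dirichlet heat flow on $B$ gives $\mu(\cdot,T)\geq1-o(1)$ at the center as $T\to0$, uniformly in $f$. So no other constant is reached in small time. Our proof uses the completeness of $N$, since the solution travels very far along geodesics.
\end{remark}

Section \ref{sec2} contains the comparison estimates and the construction of classical solutions. Section \ref{sec3} is the core of the paper and proves global approximate controllability in small time. Section \ref{sec4} establishes local exact controllability, and Section \ref{sec5} combines the two.

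As for notation, $\Delta\leq0$ is the Laplace--Beltrami operator, $|M|$ is the volume of $M$, and $u(t)$ stands for $u(\cdot,t)$. We shrink $\omega$ so that it lies in the interior of $M$. The assumptions of Theorem \ref{mainthm} are in force from now on, and $\dim N\geq1$.

\section{Classical solutions and comparison of maps}\label{sec2}

Let $\widetilde M$ and $X$ be the universal covers of $M$ and $N$. By the Cartan--Hadamard theorem, $\exp_p:T_pX\to X$ is a diffeomorphism for every $p$; we write $\log_p$ for its inverse. Parallel transport $\Pi_p^q$ along the geodesic from $p$ to $q$ depends smoothly on $(p,q)$. The distance is a convex function on $X\times X$, see \cite[Proposition II.2.2]{BH}, and its square is smooth.

Fix $\bar u\in\cS$ and a lift $\bar u:\widetilde M\to X$. This lift is equivariant with respect to a homomorphism from $\pi_1(M)$ to the deck group of $X$. By lifting a homotopy, we see that every map homotopic to $\bar u$ has a lift which is equivariant with respect to the same homomorphism. We work with these lifts, and regard invariant quantities as defined on $M$. Let $\cX$ be the set of smooth equivariant maps with $\p_\nu u=0$, with the metric
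\[
D(u,v)\triangleq\int_M\dist(u(x),v(x))\,dx .
\]
Equivariant maps correspond bijectively to sections $\xi$ of $\bar u^*TN$ through $u=\exp_{\bar u}\xi$. Since $\p_\nu\bar u=0$, we have on the boundary
\begin{equation}\label{neumann}
\p_\nu u=(d\exp_{\bar u})_\xi\nabla_\nu\xi .
\end{equation}

A \emph{path} on $[t_0,t_1]$ is an equivariant map $U:\widetilde M\times[t_0,t_1]\to X$ of class $C^{2+\alpha,1+\alpha/2}$, smooth for $t>t_0$, with $\p_\nu U=0$. Its \emph{defect} is
\[
\cR(U)\triangleq\p_tU-\tau(U)-Z(x,U).
\]
A path is a \emph{free solution} if its defect vanishes. It is a \emph{controlled solution} if its defect is compactly supported in $\omega\times(t_0,t_1)$. It then projects to a solution of \eqref{flow} with $f=\cR(U)$.

The first lemma is a version with sources of the distance estimates of Hartman \cite{Har} and Schoen and Yau \cite{SY}; see also \cite{Sri}. What matters for us is that its constants do not depend on the two paths.

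\begin{lemma}\label{compare}
Let $u,U$ be paths on $[0,s]$, and put $\rho=\dist(u,U)$ and $r=|\cR(u)-\Pi_U^u\cR(U)|$. Then
\begin{align}
D(u(s),U(s))&\leq e^{Ls}\Big(D(u(0),U(0))+\int_0^s\!\!\int_M r\Big),\label{L1}\\
\sup\rho&\leq e^{Ls}\Big(\sup_M\rho(0)+s\sup r\Big).\label{Linfty}
\end{align}
If $r=0$ and $s\leq1$, then, with $C=C(M,L)$,
\begin{equation}\label{smoothing}
\sup_M\rho(s)\leq Cs^{-n/2}D(u(0),U(0)).
\end{equation}
\end{lemma}

\begin{proof}
For $\eps>0$ the function $\Psi=(\dist^2+\eps^2)^{1/2}$ is smooth and convex on $X\times X$. The first variation formula gives, for $a\in T_pX$ and $b\in T_qX$,
\[
d\Psi_{(p,q)}(a,b)=-\Psi^{-1}\langle\log_pq,\,a-\Pi_q^pb\rangle\leq|a-\Pi_q^pb|.
\]
Let $\rho_\eps=\Psi(u,U)$. By the chain rule and convexity,
\[
(\p_t-\Delta)\rho_\eps\leq d\Psi\big(\p_tu-\tau(u),\,\p_tU-\tau(U)\big).
\]
By \eqref{field} we have $|Z(x,u)-\Pi_U^uZ(x,U)|\leq L\rho$. Hence
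\[
(\p_t-\Delta)\rho_\eps\leq L\rho_\eps+r,\qquad\p_\nu\rho_\eps=0 .
\]
As $\eps\to0$, integration over $M$ gives \eqref{L1} and the maximum principle gives \eqref{Linfty}. If $r=0$, the maximum principle gives $\rho(s)\leq e^{Ls}e^{s\Delta}\rho(0)$. The Neumann heat kernel of $M$ is bounded by $Cs^{-n/2}$ for $s\leq1$, and \eqref{smoothing} follows.
\end{proof}

Global existence follows from the argument of \cite{ES,Ham}.

\begin{prop}\label{exist}
Let $F(x,t,y)\in T_yX$ be smooth, bounded and equivariant on $\widetilde M\times[0,s]\times X$. For each $u_0\in\cX$ there is a unique path $u$ on $[0,s]$ with $u(0)=u_0$ and $\cR(u)=F(x,t,u)$. If $\p M=\emptyset$, it is smooth up to $t=0$.
\end{prop}

\begin{proof}
Write $u=\exp_{\bar u}\xi$. By \eqref{neumann}, the problem is a semilinear parabolic system for $\xi$, with principal part $\p_t-\Delta$ and boundary condition $\nabla_\nu\xi=0$. It has a unique local solution with the stated regularity, which continues as long as $\xi$ and $\nabla\xi$ are bounded; see \cite[Chapter 15]{Tay} and \cite{Ham}.

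Estimate \eqref{Linfty} with $U\equiv\bar u$ bounds $|\xi|$. So $(x,t,u)$ stays in a set which is compact modulo $\pi_1(M)$, and on which $Z+F$ has bounded derivatives. Let $e=\frac12|du|^2$. In the Bochner formula the curvature of $N$ contributes a nonpositive term, so
\[
(\p_t-\Delta)e\leq\big\langle\nabla[(Z+F)(x,t,u)],du\big\rangle+Ce\leq C(e+1).
\]
Differentiating $du(\nu)=0$ along a tangent vector $E$ of $\p M$ gives $\nabla du(E,\nu)=-du(\nabla_E\nu)$. Thus $\p_\nu e\leq C_1e$. Choose a smooth function $k>0$ on $M$ with $\p_\nu k=-C_1k$. Then $\tilde e=ke$ satisfies
\[
(\p_t-\Delta)\tilde e\leq C(\tilde e+|\nabla\tilde e|+1),\qquad\p_\nu\tilde e\leq0 .
\]
The maximum principle bounds $e$, and hence $\nabla\xi$.
\end{proof}

Two controlled solutions with matching endpoints can be concatenated. Indeed, near the junction they are pieces of one smooth free solution, by uniqueness.

The next result turns an approximate solution into a controlled solution. The control is the parallel transport of the force applied to the approximate solution, and it therefore drops out of the error estimate.

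\begin{prop}\label{shadow}
Let $U$ be a path on $[0,s]$, and let $f$ be a smooth equivariant vector field along $U$, compactly supported in $\omega\times(0,s)$. For each $u_0\in\cX$, the solution of
\begin{equation}\label{feedback}
\cR(u)=F(x,t,u),\quad u(0)=u_0,\qquad F(x,t,y)\triangleq\Pi_{U(x,t)}^yf(x,t),
\end{equation}
is a controlled solution, and
\begin{equation}\label{shadowest}
D(u(s),U(s))\leq e^{Ls}\Big(D(u_0,U(0))+\int_0^s\!\!\int_M|\cR(U)-f|\Big).
\end{equation}
\end{prop}

\begin{proof}
The field $F$ is smooth and equivariant, and $|F|=|f|$ is bounded. So Proposition \ref{exist} applies. Since $\cR(u)-\Pi_U^u\cR(U)=\Pi_U^u(f-\cR(U))$, the estimate is \eqref{L1}.
\end{proof}

\section{Reduction to the heat equation along geodesics}\label{sec3}

For $u_0,u_1\in\cX$ and $s>0$, let $\delta_s(u_0,u_1)$ be the infimum of $D(u(s'),u_1)$ over all $s'\in(0,s]$ and all controlled solutions $u$ on $[0,s']$ with $u(0)=u_0$. It increases as $s$ decreases. We set
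\[
\delta(u_0,u_1)\triangleq\lim_{s\to0}\delta_s(u_0,u_1).
\]
The purpose of this section is to prove the following.

\begin{prop}\label{approx}
We have $\delta(u_0,u_1)=0$ for all $u_0,u_1\in\cX$.
\end{prop}

We begin with three properties of $\delta$.

\begin{lemma}\label{delta}
For $u_0,u_1,u_2\in\cX$,
\begin{equation}\label{triangle}
\delta(u_0,u_1)\leq D(u_0,u_1),\qquad\delta(u_0,u_2)\leq\delta(u_0,u_1)+\delta(u_1,u_2).
\end{equation}
If $U$ is a path on $[0,s]$ from $u_0$ to $u_1$, then
\begin{equation}\label{pathcost}
\delta_s(u_0,u_1)\leq e^{Ls}\int_0^s\!\!\int_{M\setminus\omega}|\cR(U)|.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows by running the free flow for a short time. For the second, let $s,\eta>0$. Choose controlled solutions $u$ on $[0,s']$ and $U$ on $[0,s'']$, with $s',s''\leq s$, starting from $u_0$ and $u_1$ respectively, such that
\[
D(u(s'),u_1)\leq\delta(u_0,u_1)+\eta,\qquad D(U(s''),u_2)\leq\delta(u_1,u_2)+\eta .
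\]
Continue $u$ by Proposition \ref{shadow} with $f=\cR(U)$. This gives
\[
\delta_{2s}(u_0,u_2)\leq e^{Ls}(\delta(u_0,u_1)+\eta)+\delta(u_1,u_2)+\eta,
\]
and we let $s,\eta\to0$. For \eqref{pathcost}, apply Proposition \ref{shadow} with $f=\beta\cR(U)$, where $\beta\in C_c^\infty(\omega\times(0,s))$ increases to the characteristic function of $\omega\times(0,s)$.
\end{proof}

Let $\cY$ be the set of maps $\exp_{\bar u}\xi$, where $\xi$ is a bounded measurable section; maps that agree almost everywhere are identified. Such a section is the almost everywhere limit of a bounded sequence of smooth sections vanishing near $\p M$. So $\cX$ is dense in $(\cY,D)$. By \eqref{triangle}, $\delta$ is $1$-Lipschitz in each argument. It therefore extends continuously to $\cY\times\cY$, and \eqref{triangle} remains true there. We shall never need to solve \eqref{flow} with discontinuous data.

We use the following unique continuation theorem \cite{SS}. If $G$ is a connected open subset of the interior of $M$, a smooth solution of $(\p_t+\Delta)\varphi=0$ in $G\times(0,s)$ that vanishes on $O\times(0,s)$, for some nonempty open $O\subset G$, vanishes identically. Its dual form is a Runge-type property; compare \cite{Jones}.

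\begin{lemma}\label{runge}
Let $G$ be a connected open subset of the interior of $M$ that meets $\omega$. The restrictions of the functions $(\p_t-\Delta)\zeta$, with $\zeta\in C_c^\infty(G\times(0,s))$, are dense in $L^1((G\setminus\omega)\times(0,s))$.
\end{lemma}

\begin{proof}
Suppose that $\varphi\in L^\infty((G\setminus\omega)\times(0,s))$ annihilates all these functions. Extend it by zero to $G\times(0,s)$. Then $(\p_t+\Delta)\varphi=0$ in the sense of distributions, so $\varphi$ is smooth. It vanishes on $(G\cap\omega)\times(0,s)$, hence everywhere. The Hahn--Banach theorem gives the claim.
\end{proof}

We call $G$ a \emph{lifted domain} if it is a connected open subset of the interior of $M$, equipped with a continuous section $G\to\widetilde M$. We identify $G$ with its image. The values of an equivariant map over $G$ are determined by its values on this image, and the latter can be prescribed freely.

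\begin{lemma}\label{move}
Let $G$ be a lifted domain that meets $\omega$, and let $\gamma:\R\to X$ be a unit speed geodesic. Suppose that $u,v\in\cY$ agree almost everywhere outside $G$, and that
\[
u=\gamma\circ a,\qquad v=\gamma\circ b\qquad\text{on}~G,
\]
with $a,b\in L^\infty(G)$. Then $\delta(u,v)=0$.
\end{lemma}

\begin{proof}
We first pass to smooth maps. Given $\eta>0$, choose $w\in\cX$ and $a',c\in C_c^\infty(G)$ with
\[
D(w,u)\leq\eta,\qquad\|a'-a\|_{L^1(G)}\leq\eta,\qquad\|b-a-c\|_{L^1(G)}\leq\eta .
\]
Choose a connected open set $G'\Subset G$ that contains $\supp c$ and meets $\omega$. Take $\chi\in C_c^\infty(G;[0,1])$ equal to $1$ on $G'$, and define
\[
u'=\begin{cases}\exp_w\big(\chi\log_w\gamma(a')\big)&\text{on}~G,\\ w&\text{elsewhere},\end{cases}
\qquad
v'=\begin{cases}\gamma(a'+c)&\text{on}~G',\\ u'&\text{elsewhere}.\end{cases}
\]
Since $u'=\gamma(a')$ on $G'$, both maps belong to $\cX$. By convexity of the distance,
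\[
\dist(u',u)\leq(1-\chi)\dist(w,u)+\chi|a'-a|\qquad\text{on}~G,
\]
so $D(u',u)\leq2\eta$. On each of $G'$ and $G\setminus G'$ we have
\[
\dist(v',v)\leq\dist(u',u)+|b-a-c|,
\]
while $\dist(v',v)=\dist(u',u)$ outside $G$. So $D(v',v)\leq3\eta$.

Now fix $u',v'$ and let $s>0$. By Lemma \ref{runge} there is $\zeta\in C_c^\infty(G'\times(0,s))$ such that $\theta\triangleq a'+(t/s)c+\zeta$ satisfies
\[
\int_0^s\!\!\int_{G'\setminus\omega}|\p_t\theta-\Delta\theta|\leq s .
\]
Put $U=\gamma(\theta)$ on $G'$ and $U=u'$ elsewhere. This is a smooth path from $u'$ to $v'$, equal to $u'$ outside a compact subset of $G'$. By \eqref{geodesic},
\[
\int_0^s\!\!\int_{M\setminus\omega}|\cR(U)|\leq s\Big(1+\|\tau(u')\|_{L^1(M)}+|M|\sup|Z|\Big).
\]
We have no bound on $\zeta$, but the right hand side does not involve it. Letting $s\to0$ in \eqref{pathcost} gives $\delta(u',v')=0$. Hence $\delta(u,v)\leq5\eta$, and $\eta$ was arbitrary.
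\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Take a smooth triangulation of $M$, and let $Q_1,\dots,Q_m$ be its open $n$-simplices. Since $M$ is a connected manifold, any two of them are joined by a chain in which consecutive simplices share an $(n-1)$-face. So we can number them in such a way that $Q_1$ meets $\omega$, and each $Q_j$ with $j\geq2$ shares an open $(n-1)$-face $\Sigma_j$ with an earlier simplex. Set
\[
G_j\triangleq Q_1\cup\dots\cup Q_j\cup\Sigma_2\cup\dots\cup\Sigma_j .
\]
Each $G_j$ is open and connected, lies in the interior of $M$, and meets $\omega$. The set $G_m$ has full measure. Lift $Q_1$ to $\widetilde M$, and then lift $Q_2,Q_3,\dots$ in turn across $\Sigma_2,\Sigma_3,\dots$. Each new simplex is attached along exactly one face, so this defines a continuous section on $G_m$. All the $G_j$ are thus lifted domains, with relatively compact lifts.

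Let $\eta>0$. The maps $u_0,u_1$ are Lipschitz on $\widetilde M$. If the triangulation is fine enough, there are points $p_j,q_j\in X$ with
\[
\dist(u_0,p_j)\leq\eta,\qquad\dist(u_1,q_j)\leq\eta\qquad\text{on}~Q_j .
\]
For $1\leq j\leq m$ define $P_j,P_j'\in\cY$ by
\[
P_j=\begin{cases}p_j&\text{on}~G_j,\\p_i&\text{on}~Q_i,\ i>j,\end{cases}
\qquad
P_j'=\begin{cases}q_j&\text{on}~G_j,\\q_i&\text{on}~Q_i,\ i>j.\end{cases}
\]
Then $D(u_0,P_1)\leq\eta|M|$ and $D(P_1',u_1)\leq\eta|M|$.

The maps $P_j$ and $P_{j+1}$ agree almost everywhere outside $G_{j+1}$. Almost everywhere on $G_{j+1}$ they take only the values $p_j$ and $p_{j+1}$, and these two points lie on a complete geodesic. Lemma \ref{move} gives $\delta(P_j,P_{j+1})=0$. For the same reason $\delta(P'_{j+1},P'_j)=0$. Finally $P_m$ and $P_m'$ are both constant on $G_m$, so $\delta(P_m,P_m')=0$. Applying \eqref{triangle} along the chain
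\[
u_0,\ P_1,\ \dots,\ P_m,\ P_m',\ \dots,\ P_1',\ u_1
\]
gives $\delta(u_0,u_1)\leq2\eta|M|$. Since $\eta$ was arbitrary, the proposition follows.
\end{proof}

\section{Local controllability to trajectories}\label{sec4}

In this section $v$ is a free solution on $[0,T]$. We fix $0<T_0<T_1<T$ with $T_1-T_0\leq1$, and a nonempty open set $\omega_0\Subset\omega$. Constants may depend on these data.

We need the Carleman inequality of Fursikov and Imanuvilov \cite{FI}. Since it is stated there for Euclidean domains, we go through their two-weight argument on $M$.

\begin{lemma}\label{carleman}
There are a smooth function $a\geq1$ on $M$ and constants $\sigma_0,C>0$ with the following property. Let $0<s\leq1$, $\sigma\geq\sigma_0$ and $\vartheta(t)=\sigma s/(t(s-t))$. Every $z\in C^\infty(M\times[0,s])$ with $\p_\nu z=0$ satisfies
\begin{multline*}
\int_0^s\!\!\int_Me^{-2\vartheta a}\big(\vartheta|\nabla z|^2+\vartheta^3z^2\big)\\
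\leq C\int_0^s\!\!\int_Me^{-2\vartheta a}|\p_tz+\Delta z|^2+C\int_0^s\!\!\int_{\omega_0}e^{-2\vartheta a}\vartheta^3z^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Choose a smooth $\psi\geq0$ with $\psi=0$ on $\p M$ and $\nabla\psi\neq0$ on $M\setminus\omega_0$. Such a function is obtained from a Morse function by moving its critical points into $\omega_0$ with a diffeomorphism. For $\lambda\geq1$ put
\[
b_\pm=e^{\pm\lambda\psi},\qquad K=1+\max b_+,\qquad\Phi_\pm=\vartheta(b_\pm-K),\qquad w_\pm=e^{\Phi_\pm}z .
\]
Below, $c$ and $C$ are independent of $\lambda,\sigma,s$, while $C_\lambda$ may depend on $\lambda$. We take $\sigma\geq1$ and note that $\vartheta\geq4\sigma$, $|\vartheta'|\leq\vartheta^2/\sigma$ and $|\vartheta''|\leq3\vartheta^3/\sigma^2$.

Fix a sign and omit it. With $q=|\nabla\Phi|^2-\Phi_t$ we have $e^\Phi(\p_t+\Delta)z=Sw+Aw$, where
\[
Sw=\Delta w+qw,\qquad Aw=w_t-2\nabla\Phi\cdot\nabla w-(\Delta\Phi)w .
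\]
Let $m=(2\|\nabla^2\psi\|_\infty+1)\lambda\vartheta b$. In $L^2(M\times(0,s))$,
\[
\|Sw+Aw\|^2\geq2\langle Sw,Aw\rangle-2\langle Sw,mw\rangle-\|mw\|^2 .
\]
After integration by parts, the right hand side equals
\begin{equation}\label{bulk}
\iint\Big[4\nabla^2\Phi(\nabla w,\nabla w)+2m|\nabla w|^2+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-2m|\nabla\Phi|^2+r\big)w^2\Big]+B,
\end{equation}
where $r=-2\nabla\Phi\cdot\nabla\Phi_t-q_t-\Delta^2\Phi-\Delta m+2m\Phi_t-m^2$ and
\begin{multline*}
B=\int_0^s\!\!\int_{\p M}\Big[2w_\nu w_t-4w_\nu\nabla\Phi\cdot\nabla w+2\Phi_\nu|\nabla w|^2-2q\Phi_\nu w^2-2mww_\nu\\
-2(\Delta\Phi)ww_\nu+(\p_\nu\Delta\Phi+m_\nu)w^2\Big].
\end{multline*}
We have $|r|\leq C_\lambda\vartheta^3/\sigma$ and $\nabla^2\Phi=\vartheta b(\lambda^2d\psi\otimes d\psi\pm\lambda\nabla^2\psi)$. So the two terms containing $\nabla w$ in the integral in \eqref{bulk} add up to at least $2\lambda\vartheta b|\nabla w|^2$. The coefficient of $w^2$ is at least
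\[
\vartheta^3b^3\big(4\lambda^4|\nabla\psi|^4-C\lambda^3|\nabla\psi|^2\big)-C_\lambda\vartheta^3/\sigma .
\]
For large $\lambda$ and $\sigma\geq\sigma_0(\lambda)$ we obtain
\begin{equation}\label{eachsign}
\iint\big(2\lambda\vartheta b|\nabla w|^2+c\lambda^4\vartheta^3b^3w^2\big)+B\leq\|e^\Phi(\p_t+\Delta)z\|^2+C_\lambda\int_0^s\!\!\int_{\omega_0}\vartheta^3w^2 .
\end{equation}

On $\p M$ we have $w_+=w_-$, $\nabla\Phi_\pm=\pm\lambda\vartheta\psi_\nu\nu$ and $\p_\nu w_\pm=\pm\lambda\vartheta\psi_\nu w_+$. The values of $q$ and $m$ there do not depend on the sign. Hence the first five terms cancel in $B_++B_-$. The sixth contributes $-4\lambda^2\vartheta^2\psi_\nu(\Delta\psi)w_+^2$, and the last is bounded by $C_\lambda\vartheta w_+^2$. We increase $\sigma_0(\lambda)$ and use the trace inequality $\int_{\p M}w^2\leq C\int_M(|w||\nabla w|+w^2)$ to get
\[
|B_++B_-|\leq C\lambda^2\int_0^s\!\!\int_{\p M}\vartheta^2w_+^2\leq\iint\big(\lambda\vartheta|\nabla w_+|^2+C\lambda^3\vartheta^3w_+^2\big).
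\]
Now add \eqref{eachsign} for the two signs. Since $b_+\geq1$, the boundary terms are absorbed once $\lambda$ is fixed large enough. Since $\Phi_-\leq\Phi_+$ and $e^{\Phi_+}|\nabla z|\leq|\nabla w_+|+C_\lambda\vartheta|w_+|$, the lemma follows with $a=K-b_+$.
\end{proof}

The linearization of $\cR$ at $v$ acts on sections of $v^*TN$ and has the form
\[
\cL\xi=\nabla_t\xi-\Delta^v\xi-J\xi .
\]
Here $\Delta^v$ is the connection Laplacian, and the smooth endomorphism $J$ collects the curvature term and $\nabla_yZ$. We now construct smooth null controls for $\cL$, using a standard cut-off device; see for instance \cite{GP}. Fix $\chi\in C_c^\infty(\omega)$ equal to $1$ near $\overline{\omega_0}$.

\begin{lemma}\label{linear}
Let $I=[t_0,t_0+s]\subset[T_0,T_1]$, let $I'$ be its middle third, and put $W=\supp\chi\times I'$. Let $\xi_0$ be a smooth section of $v(t_0)^*TN$ with $\nabla_\nu\xi_0=0$. There are a smooth section $h$ supported in $W$ and a classical solution of
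\[
\cL\xi=h,\qquad\nabla_\nu\xi=0,\qquad\xi(t_0)=\xi_0,\qquad\xi(t_0+s)=0,
\]
such that
\begin{align}
\|\xi\|_{C^k(W)}+\|h\|_{C^k}&\leq e^{C_k/s}\|\xi_0\|_{L^\infty}\qquad(k\geq0),\label{lin1}\\
\|\xi\|_{L^\infty(M\times I)}+\|\nabla\xi\|_{L^2(M\times I)}&\leq e^{C_*/s}\|\xi_0\|_{L^\infty}.\label{lin2}
\end{align}
The constants do not depend on $I$ or $\xi_0$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth solution on $M\times I'$ of the adjoint system
\[
\nabla_t\varphi+\Delta^v\varphi+J^*\varphi=0,\qquad\nabla_\nu\varphi=0 .
\]
Embed $N$ isometrically in a Euclidean space and regard $\varphi$ as a vector valued function. Then $|\p_t\varphi+\Delta\varphi|\leq C(|\varphi|+|\nabla\varphi|)$, and $\p_\nu\varphi=0$ because $\p_\nu v=0$. Apply Lemma \ref{carleman} on $I'$ to each component and add the results. Since $\vartheta\geq4\sigma$, a fixed large $\sigma$, independent of $s$, absorbs the lower order terms. The weight $\vartheta^3e^{-2\vartheta a}$ is bounded above, and it is at least $e^{-C/s}$ on the middle half of $I'$. Together with the energy estimate for $\varphi$, this gives
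\[
\|\varphi(t_0+s/3)\|_{L^2(M)}^2\leq e^{C/s}\int_{I'}\int_{\omega_0}|\varphi|^2 .
\]
By density this holds for all terminal data in $L^2$. By duality, there is $h_0$ supported in $\overline{\omega_0}\times I'$, with $\|h_0\|_{L^2}\leq e^{C/s}\|\xi_0\|_{L^2}$, such that the Neumann solution of $\cL y=h_0$, $y(t_0)=\xi_0$, vanishes for $t\geq t_0+2s/3$.

Let $z$ be the Neumann solution of $\cL z=0$, $z(t_0)=\xi_0$. Then $y=z$ before $I'$. Let $\eta(t)$ be smooth, equal to $1$ before $I'$ and to $0$ after $I'$, with $|\eta^{(k)}|\leq C_ks^{-k}$. Define
\[
\xi=(1-\chi)y+\chi\eta z,\qquad h=\cL\xi=\chi\eta'z+[\cL,\chi](\eta z-y).
\]
Then $\xi$ has the required initial, final and boundary values, and $h$ is supported in $W$. These formulas use $y$ only at a fixed distance from $\overline{\omega_0}$, where $\cL y=0$. So $\xi$ is smooth for $t>t_0$. Interior parabolic estimates bound the left side of \eqref{lin1} by a power of $s^{-1}$ times $C_k(\|y\|_{L^2}+\|z\|_{L^2})$, which proves \eqref{lin1}. Finally,
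\[
(\p_t-\Delta)|\xi|^2+2|\nabla\xi|^2\leq C|\xi|^2+|h|^2,\qquad\p_\nu|\xi|^2=0 .
\]
The maximum principle and an integration over $M\times I$ give \eqref{lin2}.
\end{proof}

To pass to the nonlinear equation we iterate on shrinking time intervals, as in \cite{LR,ACU}. The quadratic gradient term is estimated only in $L^1$, which is enough by Lemma \ref{compare}.

\begin{prop}\label{local}
There is $\eps_*>0$ with the following property. If $u_*\in\cX$ and $\sup_M\dist(u_*,v(T_0))\leq\eps_*$, then there is a controlled solution $u$ on $[T_0,T]$ with $u(T_0)=u_*$ and $u=v$ on $[T_1,T]$.
\end{prop}

\begin{proof}
For $U=\exp_v\xi$ with $|\xi|\leq1$, we claim that on $M\times[T_0,T_1]$
\begin{equation}\label{taylor}
\big|\cR(U)-(d\exp_v)_\xi\cL\xi\big|\leq C\big(|\xi|^2+|\nabla\xi|^2\big).
\end{equation}
Indeed, in a local trivialization $(d\exp_v)_\xi^{-1}\cR(U)$ is the sum of $\p_t\xi-\Delta\xi$ and a polynomial of degree at most two in the first spatial derivatives of $\xi$. The coefficients of this polynomial are smooth in $(x,t,\xi)$. The whole expression vanishes for $\xi\equiv0$ and its linearization is $\cL$. Taylor expansion of the coefficients gives \eqref{taylor}.

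We describe one step, on an interval $[t_0,t_0+2s]\subset[T_0,T_1]$. Suppose that $u(t_0)\in\cX$ is given and that $\eps=\sup_M\dist(u(t_0),v(t_0))$ satisfies $e^{C_*/s}\eps\leq1$. By \eqref{neumann} with $v(t_0)$ in place of $\bar u$, Lemma \ref{linear} applies to $\xi_0=\log_{v(t_0)}u(t_0)$. Put
\[
U=\exp_v\xi,\qquad f=(d\exp_v)_\xi h .
\]
Then $U$ is a path from $u(t_0)$ to $v(t_0+s)$, and $|\xi|\leq1$. Define $u$ on $[t_0,t_0+s]$ by \eqref{feedback}. From \eqref{shadowest}, \eqref{taylor} and \eqref{lin2},
\[
D(u(t_0+s),v(t_0+s))\leq Ce^{2C_*/s}\eps^2 .
\]
Let $u$ evolve freely on $[t_0+s,t_0+2s]$. By \eqref{smoothing} there is $C_{**}\geq C_*$ such that
\begin{equation}\label{quadratic}
\sup_M\dist(u(t_0+2s),v(t_0+2s))\leq e^{C_{**}/s}\eps^2 .
\end{equation}
The field $F=\Pi_U^y(d\exp_v)_\xi h$ used in this step is linear in $h$, with coefficients smooth in $(x,t,\xi,y)$. It vanishes unless $(x,t)\in W$. So \eqref{lin1} gives, for every $k$ and $R$,
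\begin{equation}\label{Fsmall}
\sup|F|\leq Ce^{C/s}\eps,\qquad\|F\|_{C^k(\{\dist(y,v)\leq R\})}\leq C_{k,R}\,e^{C'_k/s}\eps .
\end{equation}

Now set $s_j=\kappa j^{-2}$ with $\kappa=3(T_1-T_0)/\pi^2$, and let $t_1=T_0$, $t_{j+1}=t_j+2s_j$. Then $t_j\uparrow T_1$. Put $\Lambda=C_{**}/\kappa$ and $\eps_*=e^{-2-6\Lambda}$. Starting from $u(t_1)=u_*$, perform the above step on each $[t_j,t_{j+1}]$. We claim that
\begin{equation}\label{decay}
\eps_j\triangleq\sup_M\dist(u(t_j),v(t_j))\leq\exp\big(-2^j-\Lambda(j^2+2j+3)\big).
\end{equation}
This holds for $j=1$. If it holds for $j$, then $e^{C_*/s_j}\eps_j\leq1$, so the step is allowed. By \eqref{quadratic} we have $\eps_{j+1}\leq e^{\Lambda j^2}\eps_j^2$, which gives \eqref{decay} for $j+1$.

Let $F_j$ be the field used in step $j$, extended by zero in time. The $F_j$ have disjoint time supports, which accumulate only at $T_1$. By \eqref{Fsmall} and \eqref{decay}, they are uniformly bounded, and all their derivatives tend to zero locally uniformly. Hence $F=\sum_jF_j$ is smooth and bounded on $\widetilde M\times[T_0,T]\times X$. It vanishes unless $(x,t)\in\supp\chi\times[T_0+s_1/3,T_1]$.

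Proposition \ref{exist} provides a controlled solution on $[T_0,T]$ with this field and initial value $u_*$. By uniqueness it coincides with $u$ on $[T_0,T_1)$. By \eqref{decay} and continuity it equals $v$ at time $T_1$, and by uniqueness it equals $v$ afterwards.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec5}

If (ii) holds, then $u$ followed by $v$ run backwards is a homotopy from $u_0$ to $v(0)$. So (i) holds.

Assume (i). Since $v(t)$ is smooth for $t>0$, we can take $\bar u=u_0$ and lift $v$ to a free solution with $v(t)\in\cX$ for $t>0$. Put
\[
T_0=\tfrac13\min\{T,1\},\qquad T_1=2T_0,
\]
and let $\eps_*$ be given by Proposition \ref{local}.

Let $\eta>0$. By continuity of $v$, there is $s\in(0,T_0/2]$ such that $D(v(t),v(s))\leq\eta$ for all $t\in[0,s]$. By Proposition \ref{approx} we have $\delta_s(u_0,v(s))=0$. So there are $s'\in(0,s]$ and a controlled solution $u$ on $[0,s']$ with
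\[
u(0)=u_0,\qquad D(u(s'),v(s'))\leq2\eta .
\]
Let $u$ evolve freely on $[s',T_0]$. The length of this interval lies between $T_0/2$ and $1$, so \eqref{smoothing} gives
\[
\sup_M\dist(u(T_0),v(T_0))\leq CT_0^{-n/2}\eta .
\]
The constant depends only on $M$ and $L$, and not on the control used so far. We fix $\eta$ so small that the right hand side is at most $\eps_*$. Proposition \ref{local} then continues $u$ to $[0,T]$, with $u(T)=v(T)$.

The projection of $u$ to $N$ is a classical solution of \eqref{flow}. Its control $f=\cR(u)$ is smooth and compactly supported in $\omega\times(0,T)$. This proves (ii). \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
For (a), take $v\equiv u_1$ in Theorem \ref{mainthm}. For (b), let $v$ be the free solution starting from $u_1$. By Proposition \ref{exist}, $v(s)\to u_1$ in $C^2$ as $s\to0$, and in $C^\infty$ if $\p M=\emptyset$. Choose $s\in(0,T)$ such that $v(s)$ lies in the prescribed neighborhood. Let $u_0$ evolve freely until time $T-s$, and then apply Theorem \ref{mainthm} on the remaining interval, of length $s$, to reach $v(s)$.
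\end{proof}

\begin{thebibliography}{99}

\bibitem{ACU} F. Alabau-Boussouira, P. Cannarsa and C. Urbani, \emph{Exact controllability to eigensolutions for evolution equations of parabolic type via bilinear control}, NoDEA Nonlinear Differential Equations Appl. 29 (2022).

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Chen} Q. Chen, \emph{Maximum principles, uniqueness and existence for harmonic maps with potential and Landau--Lifshitz equations}, Calc. Var. Partial Differential Equations 8 (1999), 91--107.

\bibitem{CKX} J.-M. Coron, J. Krieger and S. Xiang, \emph{Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy}, arXiv:2509.12779.

\bibitem{CX} J.-M. Coron and S. Xiang, \emph{Global controllability to harmonic maps of the heat flow from a circle to a sphere}, arXiv:2402.08990.

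\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{FCZ} E. Fern\'andez-Cara and E. Zuazua, \emph{Null and approximate controllability for weakly blowing up semilinear heat equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 583--616.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GP} M. Gonz\'alez-Burgos and R. P\'erez-Garc\'ia, \emph{Controllability results for some nonlinear coupled parabolic systems by one control force}, Asymptot. Anal. 46 (2006), 123--162.

\bibitem{Ham} R. S. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.

\bibitem{Har} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. 19 (1967), 673--687.

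\bibitem{JT} C. Jiao and H. M. Tai, \emph{Local exact controllability of Landau--Lifshitz--Gilbert equation}, arXiv:2606.18980.

\bibitem{Jones} B. F. Jones, Jr., \emph{An approximation theorem of Runge type for the heat equation}, Proc. Amer. Math. Soc. 52 (1975), 289--292.

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{Liu} Y. Liu, \emph{Control of harmonic map heat flow with an external field}, arXiv:1809.01447.

\bibitem{MFH} D. Mukherjee, K. Fahim and E. Hausenblas, \emph{Sphere constraints and harmonic map flow: controllability and reachability by low-mode forcing}, arXiv:2607.05687.

\bibitem{SS} J.-C. Saut and B. Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations 66 (1987), 118--139.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Compact group actions and the topology of manifolds with nonpositive curvature}, Topology 18 (1979), 361--380.

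\bibitem{Sri} S. S. Sritharan, \emph{Stochastic analysis and control of geometric evolutions}, arXiv:2612.00665.

\bibitem{Tay} M. E. Taylor, \emph{Partial differential equations III. Nonlinear equations}, 2nd ed., Springer, 2011.

\bibitem{Xiang} S. Xiang, \emph{Controlled harmonic map heat flow and blow-up from the disk to the sphere}, arXiv:2609.10129.

\end{thebibliography}

\end{document}
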